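\documentclass{amsart}

\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Sp}{\mathrm{Sp}}
\DeclareMathOperator{\Spec}{Spec}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{conjecture}{Conjecture}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\begin{document}
\title[Zilber--Pink for families with a common degeneration]{The Zilber--Pink conjecture for isogenies between families with a common degeneration}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that two one-parameter families of abelian varieties over $\Qbar$ with full joint monodromy, not both elliptic, have a common isogeny factor in only finitely many fibres, provided that there is a point at which both degenerate. The main step is a height bound, obtained by applying the method of Runge and Sprind\v{z}uk to covers of the base of two different prime levels.
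\end{abstract}
\maketitle

Let $S$ be a smooth irreducible curve over $\Qbar\subset\C$, with smooth completion $\overline S$, and let $A_1,A_2$ be polarised abelian schemes over $S$ of relative dimensions $g_1,g_2\geq 1$. The fibres which share an isogeny factor are parametrised by
\[
\Sigma:=\{s\in S(\C):\Hom(A_{1,s},A_{2,s})\neq 0\}.
\]
We say that $(A_1,A_2)$ has \emph{full monodromy} if the image of $\pi_1(S(\C))$, acting on the first homology of the fibres, is Zariski dense in $\Sp_{2g_1}\times\Sp_{2g_2}$. Unless $g_1=g_2=1$, a nonzero homomorphism imposes at least two conditions on the moduli, and one expects the following.

\begin{conjecture}\label{conj1}
If $(A_1,A_2)$ has full monodromy and $g_1g_2>1$, then $\Sigma$ is finite.
\end{conjecture}

This is an instance, in the Shimura variety $\mathcal A_{g_1}\times\mathcal A_{g_2}$, of the Zilber--Pink conjecture for curves \cite{Pink}.

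\begin{conjecture}\label{conj2}
An irreducible curve in a Shimura variety which lies in no proper special subvariety has only finitely many points on special subvarieties of codimension at least two.
\end{conjecture}

When $g_1=g_2$, Orr \cite{Orr} proved the finiteness of the set of isogenous fibres for \emph{asymmetric} curves, those on which the Hodge bundles of $A_1$ and $A_2$ have different degrees. This extends work of Habegger and Pila on $Y(1)^n$ \cite{HP12}. Daw and Orr proved Conjecture \ref{conj2} for curves in $Y(1)^n$ through $(\infty,\ldots,\infty)$ \cite{DO1}, and proved cases of it for curves in $\mathcal A_g$ with multiplicative degeneration \cite{DO2}. Recent preprints prove it for curves over $\Qbar$ in $\mathcal A_2$ \cite{OAI} and for curves in $Y(1)^3$ \cite{Papas}. Neither contains a case of Conjecture \ref{conj1}. According to \cite[\S 1]{semiab}, Alp\"oge has announced a proof of the general Zilber--Pink conjecture, without publishing the argument.

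\subsection{Statement of results}
We say that $A_i$ \emph{degenerates} at $o\in\overline S-S$ if it does not have potentially good reduction at $o$. Equivalently, its local monodromy at $o$ has infinite order.

\begin{theorem}\label{thm:main}
Conjecture \ref{conj1} holds if there is a point of $\overline S$ at which both $A_1$ and $A_2$ degenerate.
\end{theorem}

There is no condition on the degrees of the Hodge bundles, and both toric ranks may be equal to one.

\begin{corollary}\label{cor:hecke}
Let $g\geq2$, and let $C\subset\mathcal A_g\times\mathcal A_g$ be an irreducible curve over $\Qbar$ lying in no proper special subvariety. Suppose that its closure in the Baily--Borel compactification meets $\partial\mathcal A_g\times\partial\mathcal A_g$. Then only finitely many points of $C$ correspond to pairs of isogenous abelian varieties. In particular, $C$ has finite intersection with the union of all Hecke correspondences.
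\end{corollary}

Indeed, both projections of $C$ are non-constant, so the monodromy is full by the normality theorem of Deligne and Andr\'e \cite{And92}. The arithmetic input to Theorem \ref{thm:main} is the following bound.

\begin{theorem}\label{thm:height}
Suppose that $(A_1,A_2)$ has full monodromy, and that $A_1$ and $A_2$ degenerate at a common point. Let $h$ be a Weil height on $\overline S$ attached to an ample divisor. Then $\Sigma\subset S(\Qbar)$ and, if $K$ is a number field of definition, there is a constant $\kappa$ such that
\[
h(s)\leq\kappa\,[K(s):\Q]^{\kappa}\qquad\text{for all }s\in\Sigma.
\]
\end{theorem}

\begin{remark}
The common degeneration is a real restriction, and we do not prove Conjecture \ref{conj1} without it. It is, however, automatic for some standard families. For instance, let $f_1,f_2\in\Qbar[x]$ be distinct monic squarefree polynomials of degrees $2g_1,2g_2$, with $g_1g_2>1$. Then the Jacobians of
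\begin{equation}\label{eqn:hyp}
y^2=(x-t)f_1(x)\qquad\text{and}\qquad y^2=(x-t)f_2(x)
\end{equation}
have a common isogeny factor for only finitely many $t\in\C$ (see Remark \ref{rmk:example}).
\end{remark}

\subsection{Andr\'e's height bound}
Bounds of the shape of Theorem \ref{thm:height} go back to Andr\'e \cite[Ch.~X]{And89}, who deduced them from relations between values of $G$-functions. Daw and Orr \cite{DO1,DO2} and Urbanik \cite{Urb} showed how to construct such relations at finite places. At an infinite place one has to eliminate a factor of $2\pi i$, and this takes more than one period identity. Thus \cite{DO1} uses two isogenies, and \cite{Urb} uses two vanishing cycles in the same family. If $A_1$ and $A_2$ each have a single vanishing cycle $\delta_i$, then a homomorphism $\phi$ supplies just one number, $\langle\phi\delta_1,\delta_2\rangle$.

We use this number modulo primes instead. To each place $v$ at which $s$ is near the degenerate point we attach an integer $m_v$. It is the above intersection number at infinite places. It is zero at finite places, because homomorphisms preserve toric parts, as in \cite{DO1,DO2}. If $h(s)$ is large, the places with $\ell\mid m_v$ must carry a prescribed proportion $\rho_\ell$ of $h(s)$, where $\rho_\ell$ is positive and tends to zero with $1/\ell$. A prime dividing none of the nonzero $m_v$, compared with a larger prime, then gives a contradiction.

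Lifting exceptional points to level covers is the method used in \cite{CT,EHK} for points of bounded degree. Runge's method was applied to modular curves of varying level by Bilu and Parent \cite{BP}.

\section{The proof for points of small height}
We assume throughout that $(A_1,A_2)$ has full monodromy. A non-algebraic point of $S(\C)$ is a geometric generic point. A homomorphism at such a point is invariant under a finite index subgroup of the monodromy group, and so is zero. Hence $\Sigma\subset S(\Qbar)$.

To prove the two theorems, we may replace $S$ by a dense open subset of a finite cover, and $A_i$ by an isogenous abelian scheme. We may therefore assume the following.
\begin{enumerate}
\item All the data, including the points of $\overline S-S$, are defined over a number field $K$, and $h$ is invariant under $\Gal(\Qbar/K)$.
\item Each $A_i$ is principally polarised and $A_i[3]$ is constant. Hence the local monodromies are unipotent, and all homomorphisms $A_{1,s}\to A_{2,s}$ are defined over $K(s)$ \cite{Silverberg}.
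\item Each $A_i$ extends to a semi-abelian scheme $\mathcal G_i$ over a normal proper flat model $\mathcal S$ of $\overline S$ over $\mathcal O_K$. This is possible by Gabber's lemma \cite[1.6]{Del}.
\end{enumerate}
For $s\in S(\Qbar)$ put
\[
D(s):=[K(s):\Q],\qquad N(s):=D(s)\max\{2,h(s)\}.
\]
The letter $c$ denotes positive constants which depend only on the fixed data, and which may change from one occurrence to the next.

In this section we show that Theorem \ref{thm:height} implies Theorem \ref{thm:main}. The argument follows the Pila--Zannier strategy, as in \cite{HP12,Orr}, and does not use any degeneration.

\begin{proposition}\label{prop:small}
Suppose $g_1g_2>1$. For each $\kappa>0$, only finitely many $s\in\Sigma$ satisfy $h(s)\leq\kappa D(s)^\kappa$.
\end{proposition}

\subsection{Endomorphism estimates}
For a homomorphism $\phi$ of principally polarised abelian varieties, with adjoint $\phi^\dagger$, let $\|\phi\|^2$ be the trace of $\phi^\dagger\phi$ on first homology. At every complex embedding, $\|\phi\|$ is the Hilbert--Schmidt norm of $\phi$ for the Hodge metrics.

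\begin{theorem}[Masser--W\"ustholz \cite{MW}]\label{thm:MW}
For each $g$ there is a constant $c(g)$ with the following property. Let $A$ be a principally polarised abelian variety of dimension $g$ and stable Faltings height $h_F(A)$, over a number field of degree $D$. Then the group $\End(A_{\Qbar})$ is generated by elements of norm at most $c(g)\max\{D,h_F(A)\}^{c(g)}$.
\end{theorem}

This is their bound for the discriminant of the endomorphism ring, with the dependence on $D$ from \cite[\S6]{MW}, combined with Minkowski's second theorem. We apply it to $A_{1,s}\times A_{2,s}$, whose Faltings height is at most $c\max\{2,h(s)\}$. If $s\in\Sigma$, some generator has a nonzero component in $\Hom(A_{1,s},A_{2,s})$. Dividing this component by an integer, we obtain
\begin{equation}\label{eqn:phi}
\phi\in\Hom(A_{1,s},A_{2,s})\ \text{primitive},\qquad\|\phi\|\leq N(s)^c.
\end{equation}

Cover $S(\C)$ by finitely many small discs and small sectors at the punctures, and trivialise the integral homology of $A_1$ and $A_2$ on each. By Schmid's theorems \cite{Schmid}, the period maps on these charts are definable in $\R_{\mathrm{an},\exp}$. Moreover, the Hodge norms of the basis vectors and of their duals are bounded by a power of $2+\log^+(1/\varrho)$, where $\varrho$ is the distance to $\overline S-S$. At an algebraic point $s$, Liouville's inequality gives $\log^+(1/\varrho)\leq cN(s)$. Hence
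\begin{equation}\label{eqn:entries}
\text{the integer matrix of $\phi$ has entries of absolute value at most }N(s)^c.
\end{equation}
The same holds for each of the finitely many embeddings of $K$ in $\C$.

\subsection{The counting theorem}
We use the following form of the Pila--Wilkie theorem.

\begin{theorem}[Habegger--Pila {\cite[Corollary 7.2]{HP16}}]\label{thm:HP}
Let $\mathcal Z\subset\R^m\times\R^n$ be definable in $\R_{\mathrm{an},\exp}$, and let $\epsilon>0$. There is a constant $c(\mathcal Z,\epsilon)$ with the following property. Suppose that, for some $B\geq1$, the points of $\mathcal Z$ with first component in $\Z^m\cap[-B,B]^m$ have more than $c(\mathcal Z,\epsilon)B^\epsilon$ distinct second components. Then there is a continuous path $[0,1]\to\mathcal Z$ whose first component is semialgebraic and whose second component is non-constant.
\end{theorem}

Let $\check{\mathcal D}$ be the product of the Lagrangian Grassmannians of $\C^{2g_1}$ and $\C^{2g_2}$, and let $\mathcal D\subset\check{\mathcal D}$ be the product of the two Siegel spaces. For a linear map $\psi:\C^{2g_1}\to\C^{2g_2}$, put
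\[
\check{\mathcal D}_\psi:=\{(\mathcal F_1,\mathcal F_2)\in\check{\mathcal D}:\psi(\mathcal F_1)\subset\mathcal F_2\}.
\]

\begin{lemma}\label{lem:codim}
If $g_1g_2>1$ and $\psi$ is real and nonzero, then $\check{\mathcal D}_\psi$ has codimension at least two at each of its points in $\mathcal D$.
\end{lemma}

\begin{proof}
Let $(\mathcal F_1,\mathcal F_2)$ be such a point. Since $\psi$ is real, its restriction to $\mathcal F_1$ is nonzero. Choose bases of $\mathcal F_1$ and $\mathcal F_2$, orthonormal for the Hodge metrics, in which this restriction is a real rectangular diagonal matrix $J$ with $J_{11}>0$. The Lagrangians near $\mathcal F_i$ are the graphs of the maps $\mathcal F_i\to\overline{\mathcal F}_i$ whose matrix $X_i$, in the chosen basis and its conjugate, is symmetric. In these coordinates $\check{\mathcal D}_\psi$ is given by $JX_1=X_2J$. The $(1,1)$ entry is a nontrivial linear equation. An independent one is given by the $(1,2)$ entry if $g_1\geq2$, and by the $(2,1)$ entry if $g_2\geq2$.
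\end{proof}

\subsection{Conclusion of proof}
By Northcott's theorem, it suffices to bound $D(s)$ for $s$ as in Proposition \ref{prop:small}. For a chart $\Omega$ with period map $\tau:\Omega\to\mathcal D$, consider the definable set
\[
\mathcal Z:=\{(\psi,t):\psi\text{ real and nonzero},\ t\in\Omega,\ \tau(t)\in\check{\mathcal D}_\psi\}.
\]
The conjugates of $s$ over $K$ lie in $\Sigma$, and some chart contains at least $D(s)/c$ of them. By \eqref{eqn:entries}, each of these gives a point of $\mathcal Z$ whose first component is an integer matrix with entries bounded polynomially in $D(s)$. If $D(s)$ is large, Theorem \ref{thm:HP}, applied with a small enough $\epsilon$, gives a path $(\psi(u),t(u))$ in $\mathcal Z$ with $\psi(u)$ semialgebraic and $t(u)$ non-constant.

Let $\mathcal M$ be the complex Zariski closure of the set of $\psi(u)$, so that $\dim\mathcal M\leq1$. By Lemma \ref{lem:codim}, the variety
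\[
\{(\psi,\mathcal F)\in\mathcal M\times\check{\mathcal D}:\mathcal F\in\check{\mathcal D}_\psi\}
\]
has dimension at most $\dim\check{\mathcal D}-1$ at each point $(\psi(u),\tau(t(u)))$. Hence all the points $\tau(t(u))$ lie in a proper algebraic subset of $\check{\mathcal D}$. By the identity theorem, this subset contains the period image of the whole universal cover of $S(\C)$. But the Zariski closure of that image is invariant under monodromy, hence under $\Sp_{2g_1}\times\Sp_{2g_2}$, which acts transitively on $\check{\mathcal D}$. This contradiction proves Proposition \ref{prop:small}.

\section{The Runge--Sprind\v{z}uk strategy}
The preceding argument fails when $h(s)$ is very large compared with $D(s)$, since $s$ then has too few conjugates for the size of $\phi$. We now rule out such points.

For a place $v$ of a number field $F$, let $|\cdot|_v$ extend the usual absolute value on $\Q$, and put $n_v:=[F_v:\Q_v]/[F:\Q]$. For $\xi\in F^\times$ write
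\[
\lambda_v(\xi):=n_v\log^+|1/\xi|_v,\qquad\text{so that}\qquad h(\xi)=\sum_v\lambda_v(\xi).
\]
The \emph{size} of a polynomial is the maximum of its partial degrees and the absolute logarithmic affine height of its vector of coefficients.

\subsection{The decomposition theorem}
Let $\Phi\in F[X,Y]$ be irreducible, and monic of degree $d\geq 1$ in $Y$. Suppose that its $d$ roots, which we call \emph{branches}, lie in $\Qbar[[w]]$, where $w^n=X$. An \emph{Eisenstein system} is a family of real numbers $E_v\geq1$, almost all equal to $1$, with the following property: under every embedding $\Qbar\to\C_v$ inducing $v$, each branch converges on the disc $|w|_v^n<1/E_v$ and is bounded there by $E_v$.

The quantitative Eisenstein theorem of Dwork, Robba, Schmidt and van der Poorten, in the ramified form proved by Bilu and Borichev \cite{BB}, implies that there is an Eisenstein system with $\sum_vn_v\log E_v$ bounded by an absolute polynomial in $n$ and the size of $\Phi$. Fix an Eisenstein system, and an integer $\Lambda\geq2$ which bounds $n$, the size of $\Phi$, and $\sum_vn_v\log E_v$.

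Let $(\xi,\eta)\in F^\times\times F$ be a zero of $\Phi$. Call $v$ \emph{close} if $|\xi|_v<1/E_v$. Then
\begin{equation}\label{eqn:far}
\sum_{v\text{ not close}}\lambda_v(\xi)\leq\Lambda.
\end{equation}
At each close place, fix an embedding $\Qbar\to\C_v$ and an $n$th root $w_v$ of $\xi$. Some branch takes the value $\eta$ at $w_v$. We choose one and call it $y_v$.

Say that a set $Z$ of branches is \emph{rational} if $\prod_{y\in Z}(Y-y)$ lies in $F[[X]][Y]$. The next result is a version of the decomposition theorem of Weil and Sprind\v{z}uk (see \cite{Bom,BM}). We give the usual proof by an auxiliary polynomial, because we need an error term which is polynomial in $\Lambda$ and independent of $F$.

\begin{proposition}\label{prop:decomp}
There is an absolute constant $c$ such that, for every rational set $Z$ of branches and every integer $T\geq1$,
\[
\sum_{v\text{ close},\ y_v\in Z}\lambda_v(\xi)\leq\Bigl(\frac{\#Z}{d}+\frac{2\Lambda^2}{T}\Bigr)h(\xi)+(\Lambda T)^c.
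\]
\end{proposition}

\begin{proof}
We may assume that $Z$ is nonempty. Put $\Psi:=\prod_{y\in Z}(Y-y)$ and $T':=\lfloor T\#Z/d\rfloor+1$. The polynomials $Q\in F[X,Y]$ with $\deg_XQ<T'$ and $\deg_YQ<d$ form a space of dimension $dT'>T\#Z$. Hence the map from this space to $F[[X]][Y]/(\Psi,X^T)$ has a nonzero kernel.

Let $\epsilon_v$ be $2$ at infinite places and $1$ at finite places. On the disc $|X|_v<1/E_v$, the coefficients of $\Psi$ are bounded by $(\epsilon_vE_v)^d$. So the coefficients of the remainders of $1,Y,\ldots,Y^{d-1}$ modulo $\Psi$ are bounded by $(\epsilon_vE_v)^{2d^2}$. By Cauchy's inequalities, the matrix of our map in the monomial bases has entries bounded by $(\epsilon_vE_v)^{2d^2+T}$. Cramer's rule now gives a nonzero $Q$ in the kernel, of size at most $(\Lambda T)^c$.

Put $\beta:=Q(\xi,\eta)$. If $\beta=0$, then $\xi$ is a root of the resultant of $Q$ and $\Phi$ with respect to $Y$. This resultant is nonzero, since $\Phi$ is irreducible and $\deg_YQ<d$. Hence $h(\xi)\leq(\Lambda T)^c$, and the inequality holds.

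Suppose that $\beta\neq0$. Let $\delta_v$ be $dT'$ at infinite places and $1$ at finite places, and let $|Q|_v$ be the largest absolute value of a coefficient of $Q$. If $v$ is close and $y_v\in Z$, then $Q(w^n,y_v(w))$ is divisible by $w^{nT}$, so the Schwarz lemma gives
\[
|\beta|_v\leq\delta_v|Q|_vE_v^{d+T}|\xi|_v^T.
\]
At all other places we use
\[
|\beta|_v\leq\delta_v|Q|_v\max\{1,|\xi|_v\}^{T'}\max\{1,|\eta|_v\}^d.
\]
By the product formula, $T$ times the sum in the proposition is at most
\[
T'h(\xi)+d\,h(\eta)+(\Lambda T)^c.
\]
Since $\Phi$ is monic in $Y$, we have $h(\eta)\leq\Lambda h(\xi)+\Lambda^c$, and the result follows.
\end{proof}

\subsection{Covers of prime level}
Let $o$ be a point at which both families degenerate, and let $\mathbb T_i\neq0$ be the maximal torus of the fibre of $\mathcal G_i$ at $o$. By Riemann--Roch, there is a non-constant function $x\in K(\overline S)$ whose only zero is $o$. Let $e$ be its degree. After shrinking $S$, we may assume that $x$ is a finite \'etale map from $S$ onto an open subset $U$ of $\mathbb G_m$. It is enough to prove Theorem \ref{thm:height} for the height $h(s)=h(x(s))$.

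For a prime $\ell$, let
\[
\mathcal H_\ell:=\underline{\Hom}(A_1[\ell],A_2[\ell]).
\]
This is a finite \'etale cover of $S$ of degree $\ell^b$, where $b:=4g_1g_2$. We first show that it has a small equation.

\begin{lemma}\label{lem:equation}
There is a regular function $y$ on $\mathcal H_\ell$, defined over $K$, whose characteristic polynomial $\Phi_\ell$ with respect to $x:\mathcal H_\ell\to U$ is separable, lies in $K[X,Y]$, and has size at most $\ell^c$.
\end{lemma}

\begin{proof}
Embed $A:=A_1\times_SA_2$ in a projective space over $K$, using a symmetric relatively very ample line bundle and an embedding of $\overline S$. By the theorem of Silverman and Tate \cite[Theorem A]{Silverman}, the torsion points of $A_t$ have height at most $c(1+h(t))$.

Fix $a_0\in U(K)$. There are at most $\ell^c$ points of $A[\ell]$ above $a_0$. A nonzero polynomial of degree $k$ cannot vanish at all points with coordinates in $\{0,\ldots,k\}$. So there are linear forms $l_0,l_1$, with integer coefficients bounded by $\ell^c$, such that $u:=l_1/l_0$ is defined and injective on these torsion points. Distinct points $(t,\psi)$ of $\mathcal H_\ell$ have distinct graphs in $A[\ell]$. Hence, for some integer $0\leq j\leq\ell^c$, the rational function
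\[
y_0(t,\psi):=\prod_{P\in A_{1,t}[\ell]}\bigl(j-u(P,\psi P)\bigr)
\]
separates the points of $\mathcal H_\ell$ above $a_0$. Its characteristic polynomial is therefore separable.

Let $r\in K(X)$ be a coefficient of this polynomial. For all but finitely many $a\in U(\Qbar)$, the form $l_0$ vanishes at no point of $A[\ell]$ above $a$. For such $a$, the formula for $y_0$ gives
\[
h(r(a))\leq\ell^c(1+h(a)).
\]
Letting $h(a)$ tend to infinity, we see that $k:=\deg r\leq\ell^c$. Write $r=p/q$ in lowest terms, with $q$ monic. Choose $2k+1$ roots of unity $a$ outside the exceptional set. The pair $(p,q)$ spans the space of solutions, in polynomials of degree at most $k$, of the linear equations $p(a)=r(a)q(a)$. By Cramer's rule, $p$ and $q$ have size at most $\ell^c$.

Let $y$ be $y_0$ multiplied by the product of all the denominators $q(x)$. Its characteristic polynomial has the required properties. Since $y$ is integral over $K[x]$ and $\mathcal H_\ell$ is normal, $y$ is regular.
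\end{proof}

Now fix $s\in\Sigma$, and $\phi$ as in \eqref{eqn:phi}. Put $F:=K(s)$ and $\xi:=x(s)$. The pair $(s,\phi\bmod\ell)$ is a point $P\in\mathcal H_\ell(F)$. Let $\mathcal C$ be the connected component of $\mathcal H_{\ell,F}$ containing $P$. Having a rational point, $\mathcal C$ is geometrically connected. It is not the zero section, because $\phi$ is primitive.

Let $\Phi\in F[X,Y]$ be the irreducible factor of $\Phi_\ell$ corresponding to $\mathcal C$, and put $\eta:=y(P)$. By Gelfond's inequality, $\Phi$ has size at most $\ell^c$. The local monodromy at $o$ has the form $1+\nu$ with $\nu^2=0$, so its order modulo $\ell$ divides $\ell$. We may therefore take $n=e\ell$.

The branches of $\Phi$ correspond to the points $(\tilde s,\psi)\in\mathcal C(\Qbar((w)))$ with $x(\tilde s)=w^n$. Each such $\tilde s$ specialises to $o$. Since $\mathcal G_i[\ell]$ is \'etale in characteristic zero, the points of $\mathbb T_i[\ell]$ lift uniquely along $\tilde s$. They give a subgroup $W_i\subset A_{i,\tilde s}[\ell]$. We call the branch \emph{orthogonal} if $\psi(W_1)$ is orthogonal to $W_2$ for the Weil pairing.

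Orthogonality is preserved by the action of $\Gal(\Qbar/F)$ on coefficients, and by the substitutions $w\mapsto\zeta w$ with $\zeta^n=1$. Hence the set of orthogonal branches and its complement are both rational. Let $\rho_\ell$ be the proportion of branches which are orthogonal.

Over $\C$ this has the following description. On a small punctured disc around $o$, the lattice of vanishing cycles $L_i:=H_1(\mathbb T_i,\Z)$ is a constant, nonzero, primitive, isotropic sublattice of $H_1(A_{i,t},\Z)$. The group $W_i$ is $L_i/\ell L_i$, and the Weil pairing is the reduction of the polarisation form $\langle\ ,\ \rangle$.

\begin{lemma}\label{lem:rho}
There is an $\ell_0$, independent of $s$, such that $\ell^{-b}\leq\rho_\ell\leq2/\ell$ for all primes $\ell\geq\ell_0$.
\end{lemma}

\begin{proof}
By strong approximation \cite{Nori}, a finitely generated Zariski dense subgroup of $\Sp_{2g_1}(\Z)\times\Sp_{2g_2}(\Z)$ surjects onto
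\[
G:=\Sp_{2g_1}(\F_\ell)\times\Sp_{2g_2}(\F_\ell)
\]
for all large $\ell$. Choose $\ell_0\geq3$ so that this holds for the monodromy group. The branches are in bijection with the points of $\mathcal C(\C)$ above a small nonzero value of $x$. Above each of the $e$ corresponding points $t\in S(\C)$, these form the $G$-orbit of a nonzero map $\psi:V_1\to V_2$, where $V_i:=H_1(A_{i,t},\F_\ell)$. It suffices to prove the bounds for each such orbit.

For the upper bound, fix nonzero vectors $u_i\in W_i$, and let $(\gamma_1,\gamma_2)$ be uniformly distributed in $G$. The $\gamma_iu_i$ are independent and uniformly distributed among nonzero vectors. The probability that $\psi\gamma_1u_1=0$ is at most $1/\ell$. Given that this vector is nonzero, the probability that it is orthogonal to $\gamma_2u_2$ is at most $1/\ell$.

The orbit has at most $\ell^b$ elements, so for the lower bound we need only one orthogonal element. Define $\theta\in\End(V_1)$ by $\langle\theta u,u'\rangle=\langle\psi u,\psi u'\rangle$. Then $\theta$ is self-adjoint. As $\ell$ is odd, it follows that $\F_\ell[\theta]u$ is isotropic for every $u$. Let $I_1$ be a maximal $\theta$-stable isotropic subspace of $V_1$. It is Lagrangian, since for $u\in I_1^\perp$ the space $I_1+\F_\ell[\theta]u$ is again $\theta$-stable and isotropic. The space $\psi(I_1)$ is isotropic, and so lies in a Lagrangian $I_2\subset V_2$. By Witt's theorem, there is $(\gamma_1,\gamma_2)\in G$ with $\gamma_iW_i\subset I_i$. Then $\gamma_2^{-1}\psi\gamma_1$ is orthogonal.
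\end{proof}

\subsection{Local invariants}
For the places $v$ of $K$, fix numbers $r_v\geq1$, almost all equal to $1$, as follows. If $v$ is infinite, the set $\{|x|_v<1/r_v\}$ should lie in a small disc around $o$ as above. If $v$ is finite, every point of $\overline S(\C_v)$ with $|x|_v<1/r_v$ should have the same reduction in $\mathcal S$ as $o$. Such numbers exist because $o$ is the only zero of $x$, and this remains true on almost all fibres of $\mathcal S$. We use the same notation for places of $F$.

Choose an Eisenstein system for $\Phi$ with $E_v\geq r_v$ and $\Lambda\leq\ell^c$.

If $v$ is an infinite place of $F$ with $|\xi|_v<1/r_v$, let $m_v\geq0$ generate the ideal of $\Z$ spanned by the numbers $\langle\phi\delta_1,\delta_2\rangle$, for $\delta_i\in L_i$, in the complex fibre given by $v$. At all other places put $m_v:=0$. These integers do not depend on $\ell$. By \eqref{eqn:entries},
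\begin{equation}\label{eqn:product}
\prod_{v:\,m_v\neq0}m_v\leq N(s)^{cD(s)}.
\end{equation}

\begin{lemma}\label{lem:local}
Suppose that $\Phi(\xi,Y)$ is separable, and let $v$ be a close place. Then the branch $y_v$ is orthogonal if and only if $\ell\mid m_v$.
\end{lemma}

\begin{proof}
The pair $(w^n,y_v(w))$ maps the disc $|w|_v\leq|w_v|_v$ to the curve $\Phi=0$. This map lifts to the normalisation of that curve, which contains $\mathcal C$ and maps to $\overline S$. By separability, $P$ is the only point of $\mathcal C$ with coordinates $(\xi,\eta)$, so the lift sends $w_v$ to $P$.

If $v$ is infinite, it follows that the homomorphism $\psi$ along the branch is the parallel transport of $\phi\bmod\ell$. The claim then follows from the description of $W_i$ by vanishing cycles.

Suppose that $v$ is finite, possibly dividing $\ell$. We must show that $y_v$ is orthogonal. Let $\widehat{\mathcal O}$ be the completed local ring of $\mathcal S$ at the reduction of $o$. The maximal torus of the closed fibre of $\mathcal G_i$ lifts uniquely to a formal subtorus of $\mathcal G_i$ over $\widehat{\mathcal O}$ \cite[II.1]{FC}. Its $\ell$-torsion is finite, and so defines a finite flat subgroup $M_i\subset\mathcal G_i[\ell]$ over $\widehat{\mathcal O}$. This construction is compatible with restriction to the sections $s$ and $o$, and we have the following.
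\begin{enumerate}
\item At $s$, we have $\phi(M_1)\subset M_2$, because $\phi$ extends to the semi-abelian models over $\mathcal O_{F_v}$ \cite[I.2.7]{FC} and preserves their formal tori. Moreover $M_2$ is isotropic, by Grothendieck's orthogonality theorem \cite[IX, 2.4 and 5.2]{SGA7}.
\item At $o$, we have $\mathbb T_i[\ell]\subset M_i$, because $\mathbb T_i$ extends to a subtorus of the restriction of $\mathcal G_i$ to the section $o$ \cite[I.2.9]{FC}.
\end{enumerate}

Let $R$ be the affinoid algebra of the disc $|w|_v\leq|w_v|_v$ over $\C_v$. The image of this disc in $\overline S$ consists of points with the same reduction as $o$. Hence $\Spec R\to\mathcal S$ factors through $\Spec\widehat{\mathcal O}$, and the $M_i$ pull back to finite \'etale groups over $R$. The preimage of $S$ in $\Spec R$ is connected. On it, the condition that $\psi(M_1)$ be orthogonal to $M_2$ is open and closed. By (1) it holds at $w_v$, so it holds over $\C_v((w))$. By (2) and the uniqueness of lifts, $W_i\subset M_i$. Hence $\psi(W_1)$ is orthogonal to $W_2$.
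\end{proof}

\begin{proposition}\label{prop:equi}
For every prime $\ell$ and every integer $T\geq1$,
\[
\Bigl|\sum_{v:\,\ell\mid m_v}\lambda_v(\xi)-\rho_\ell\,h(s)\Bigr|\leq\frac{h(s)}{T}+(\ell T)^c,
\]
where $c$ is independent of $s$, $\ell$ and $T$.
\end{proposition}

\begin{proof}
If $\Phi(\xi,Y)$ is not separable, then $\xi$ is a root of the discriminant of $\Phi$. In that case $h(s)\leq\ell^c$, and the inequality is trivial. Otherwise, apply Proposition \ref{prop:decomp}, with $2\Lambda^2T$ in place of $T$, to the set of orthogonal branches. By Lemma \ref{lem:local} and \eqref{eqn:far}, this gives the upper bound for the sum. Applied to the complementary set of branches, the same argument gives
\[
\sum_{v:\,\ell\nmid m_v}\lambda_v(\xi)\leq(1-\rho_\ell)h(s)+\frac{h(s)}{T}+(\ell T)^c.
\]
The lower bound follows, since the two sums add up to $h(s)$.
\end{proof}

\subsection{Completion of proof}
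By \eqref{eqn:product} and Chebyshev's lower bound for products of primes, there is a prime $\ell$ with
\[
\ell_0\leq\ell\leq cD(s)\log N(s)
\]
which divides none of the nonzero $m_v$. Choose a second prime $\ell'$ with $4\ell^b\leq\ell'\leq8\ell^b$. If $\ell\mid m_v$ then $m_v=0$, and so $\ell'\mid m_v$. Therefore
\[
\sum_{v:\,\ell\mid m_v}\lambda_v(\xi)\leq\sum_{v:\,\ell'\mid m_v}\lambda_v(\xi).
\]
By Lemma \ref{lem:rho}, $\rho_\ell\geq\ell^{-b}$ and $\rho_{\ell'}\leq\frac12\ell^{-b}$. Applying Proposition \ref{prop:equi} to both sides with $T=8\ell^b$, we obtain
\[
\ell^{-b}h(s)\leq\tfrac12\ell^{-b}h(s)+\tfrac14\ell^{-b}h(s)+\ell^c.
\]
Hence
\[
h(s)\leq\ell^c\leq\bigl(cD(s)\log N(s)\bigr)^c.
\]
The right-hand side is polynomial in $D(s)$ and $\log\max\{2,h(s)\}$, so $h(s)\leq cD(s)^c$. This proves Theorem \ref{thm:height}. Together with Proposition \ref{prop:small}, it proves Theorem \ref{thm:main}.

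\begin{remark}\label{rmk:example}
We check the hypotheses for the Jacobians of the curves \eqref{eqn:hyp}. For the $i$th family, the local monodromies at the roots of $f_i$ are squares of symplectic transvections. Their vanishing cycles form a basis of rational homology, with pairwise intersection numbers $\pm1$. Their logarithms therefore generate $\mathfrak{sp}_{2g_i}$ (compare \cite[\S10.1]{KS}). At a root of one polynomial which is not a root of the other, the monodromy has infinite order in one factor and is trivial in the other. By Goursat's lemma, the joint monodromy is full.

As $t\to\infty$, the branch points $t$ and $\infty$ collide, and both stable limits are irreducible curves with one node. So both families degenerate at $\infty$, with toric rank one. If $g_1=g_2$, the two families have the same numbers and types of singular fibres, so their Hodge bundles have the same degree by the formula of Cornalba and Harris \cite{CH}. These examples are therefore not asymmetric.
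\end{remark}

\begin{remark}
Theorem \ref{thm:main} has a consequence which needs no boundary hypothesis. Under the assumptions of Conjecture \ref{conj1}, there is a finite set of primes outside which $A_{1,s}$ has potentially good reduction whenever it is isogenous to $A_{2,s}$. If there is a common degenerate point, this follows from the finiteness of $\Sigma$. If there is none, then the closed subsets of $\mathcal S$ on which $\mathcal G_1$ and $\mathcal G_2$ fail to be abelian meet above only finitely many primes. The claim then follows because isogenous abelian varieties have the same places of bad reduction.
\end{remark}

\end{document}
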